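# The distribution of Eisenstein Hecke algebras over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazur asked what can be said about the rank and Newton polygon of the Hecke algebra of prime level, completed at an Eisenstein prime. We give a statistical answer for Drinfeld modular curves. As the level ranges over primes of $\mathbb F_q[t]$ of growing degree, the completion at the Eisenstein prime above $\ell$ is distributed like the quotient of $\mathbb Z_\ell[[x]]$ by a random power series with prescribed constant term. In particular, its rank is at least $r$ with probability $\ell^{1-r}$, as a heuristic of Wake and Wang-Erickson predicts. We obtain each probability with a power saving error term, for every fixed $q$ that is large in terms of the event and has order at least $4$ modulo $\ell$. The main inputs are a description of the Hecke algebra by Frobenius fixed points on tuples of transvections, and a vanishing theorem for the cohomology of pure braid groups.

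## 1. Introduction

Let $N$ be a prime, and let $\ell\ge5$ be a prime dividing $N-1$. Mazur [Maz77] showed that some cuspidal eigenform of weight $2$ and level $N$ is congruent to the Eisenstein series modulo a prime above $\ell$. The corresponding completion of the cuspidal Hecke algebra has the form $\mathbb Z_\ell[x]/(F)$, where $x$ generates the Eisenstein ideal and $F(0)$ is a unit times $N-1$. The degree of $F$ counts the eigenforms congruent to the Eisenstein series, and its Newton polygon records the depths of the congruences. These invariants vary erratically with $N$, and Mazur asked whether anything general can be said about them [Maz77, II.19].

Wake and Wang-Erickson [WWE20] showed that the degree of $F$ is governed by the vanishing of a sequence of Massey products, each lying in a line over $\mathbb F_\ell$. This leads to the heuristic that $\deg F\ge r$ for a proportion $\ell^{1-r}$ of levels. We prove this prediction over $\mathbb F_q(t)$ for fixed large $q$, together with a refinement describing the distribution of $F$ itself.

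### 1.1. Main results

The following assumptions are in force throughout.

**Hypotheses 1.1.1.** Let $q$ be a prime power and $\ell\nmid q$ a prime. The order $e$ of $q$ in $\mathbb F_\ell^\times$ is at least $4$, and $n$ is a positive multiple of $e$.

Thus $\ell\ge5$, $\ell\mid q^n-1$ and $\ell\nmid q^2-1$.

Let $P\in\mathbb F_q[t]$ be a monic prime of degree $n$, and let $J_0(P)$ be the Jacobian of the Drinfeld modular curve $X_0(P)$. Let $\mathbb T\subset\operatorname{End}J_0(P)$ be the ring generated by the Hecke operators $T_Q$ for primes $Q\ne P$. The *Eisenstein ideal* is generated by the elements $T_Q-1-q^{\deg Q}$. Together with $\ell$, it generates a maximal ideal, and we write $\mathbb T_P$ for the completion there. This ring is finite and free over $\mathbb Z_\ell$.

We begin with the simplest case of our results. Probabilities and averages over $P$ refer to the uniform measure on monic primes of degree $n$.

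**Theorem 1.1.2.** *Let $r\ge1$, and suppose $q\ge(2\ell^r)^{8\ell^{3r}}$. Then*
$$\left|\operatorname{Prob}_P\big(\operatorname{rank}_{\mathbb Z_\ell}\mathbb T_P\ge r\big)-\ell^{1-r}\right|\le q^{\frac14-\frac{n}{\ell^{3r}}}.$$

For the general statement, put $\Lambda=\mathbb Z_\ell[[x]]$. As in Mazur's setting, $\mathbb T_P\simeq\Lambda/(F_P)$, where $x$ generates the Eisenstein ideal, $F_P$ is a distinguished polynomial, and $F_P(0)$ is a unit times $q^n-1$. See [Pál07] or Proposition 4.2.2 below.

Changing the generator changes the ideal $(F_P)$ by a substitution $x\mapsto xu$ with $u\in\Lambda^\times$. We remove this ambiguity by choosing $u$ at random. For an ideal $I\subset\Lambda$ of finite index, define
$$p_I(P)=\operatorname{Prob}_{u}\big(F_P(xu)\in I\big),$$
using Haar measure on $\Lambda^\times$. Our model for $F_P$ is
$$f=(q^n-1)+a_1x+a_2x^2+\cdots,$$
where the $a_i\in\mathbb Z_\ell$ are independent and Haar distributed.

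**Theorem 1.1.3.** *Let $I\subsetneq\Lambda$ be an ideal of finite index $\nu$, and suppose $q\ge(2\nu)^{8\nu^3}$. Then*
$$\big|\mathbb E_P\,p_I(P)-\operatorname{Prob}(f\in I)\big|\le q^{\frac14-\frac n{\nu^3}}.$$

Taking $I$ to be generated by monomials in $\ell$ and $x$ gives the law of the Newton polygon.

**Corollary 1.1.4.** *Let $k_1\ge\dots\ge k_r\ge1$, and put $\nu=\ell^{2k_1+k_2+\dots+k_r}$. Suppose $\ell^{k_1}\mid q^n-1$ and $q\ge(2\nu)^{8\nu^3}$. The proportion of $P$ for which $\ell^{k_i}$ divides the coefficient of $x^i$ in $F_P$ for every $1\le i\le r$ differs from $\ell^{-(k_1+\dots+k_r)}$ by at most $q^{1/4-n/\nu^3}$.*

These three statements are proved in §6.2.

**Remark 1.1.5.** By Möbius inversion over the ideals containing $(\ell,x)^k$, Theorem 1.1.3 also gives the distribution of the finite ring $\mathbb T_P/(\ell,x)^k$, once $q$ is large in terms of $\ell$ and $k$.

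### 1.2. Overview of the proof

The Galois representations attached to $\mathbb T_P$ send inertia at each root of $P$ to a transvection. A transvection is specified by a vector, so such a representation is specified by an $n$-tuple of vectors fixed by Frobenius. We show that $p_I(P)$ is proportional to the number of Frobenius fixed points in a finite set $X_I^n$ of such tuples. As $P$ varies, these sets form a Hurwitz-type cover of configuration space.

We then shrink $I$ one step at a time. If $I'\subset I$ has index $\ell$, the difference $p_{I'}-p_I/\ell$ is proportional to the trace of Frobenius on a local system $W$. We show that the cohomology of $W$ vanishes in a range linear in $n$. The trace formula gives cancellation in the sum over $P$.

### 1.3. The main new points

We never compute the stable cohomology of the covers $X_I^n$, which have many components. Instead, we use the primality of $P$. Frobenius permutes its roots cyclically, so only very particular summands contribute to the trace. On each of them, a bounded number of strands already support a braid group with no invariant vectors.

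Proving this last assertion amounts to showing that no obstruction to deforming the Eisenstein representation vanishes identically, at any order. We reduce it to the linear independence of the functions $\xi^{-1},1,\xi,\xi^2$ on four points of $\mathbb F_\ell^\times$.

### 1.4. Discussion of the hypotheses

Those four points are the reason for assuming $e\ge4$. The assumption says that the mod $\ell$ cyclotomic character has order at least $4$, which over $\mathbb Q$ is the condition $\ell\ge5$. We do not treat $e\le3$.

Our probabilities are exact in the limit $n\to\infty$ with $q$ fixed. However, the lower bound on $q$ depends on $I$, so we do not obtain the whole distribution for any single $q$. We have not optimized this bound. We prove nothing about the corresponding problem over $\mathbb Q$.

### 1.5. Past work

Over $\mathbb Q$, Merel [Mer96] gave a numerical criterion for the rank to exceed $1$, and Lecouturier [Lec21] gave one for it to exceed $2$. Calegari and Emerton [CE05] identified the Hecke algebra with a deformation ring. Wake and Wang-Erickson [WWE20] related its rank and Newton polygon to Massey products. For Drinfeld modular curves, Gekeler [Gek86] computed the cuspidal group, and Pál [Pál07] established the analogues of Mazur's structural results. We know of no earlier published determination of the distribution of the rank in either setting.

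Counting points on Hurwitz spaces with $q$ fixed goes back to Ellenberg, Venkatesh and Westerland [EVW16]. Ellenberg and Landesman [EL23] used such covers to parameterize Selmer classes, and Landesman and Levy [LL25] computed stable homology for general groups. The closest work in method is that of Ellenberg and Shusterman [ES26]. They average arithmetic functions over conductors, using vanishing theorems for braid group representations attached to racks with cocycles. Theorem 3.1.1 below is a statement of the same kind, which we prove directly in the form we need.

### 1.6. Outline

Section 2 collects background, and §3 proves the vanishing theorem. In §4 we identify the Hecke algebra through Frobenius fixed points. In §5 we construct $W$ and compute its local monodromy. The main results follow in §6.

### 1.7. Notation

We write $\kappa$ for the $\ell$-adic cyclotomic character. Frobenius elements are arithmetic unless stated otherwise. A *coefficient ring* is a complete noetherian local $\mathbb Z_\ell$-algebra $A$ with residue field $\mathbb F_\ell$, and $\mathfrak m_A$ is its maximal ideal. Vectors are columns. We write $B_n$ and $PB_n$ for the braid and pure braid groups.

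## 2. Background

We recall facts about Drinfeld modular Jacobians in §2.1 and about fundamental groups in §2.2. In §2.3 we explain how vanishing of cohomology bounds an average over primes.

### 2.1. Drinfeld modular Jacobians

**Theorem 2.1.1** ([Dri74], [Gek86], [GR96]). *The ring $\mathbb T$ is reduced, and finite and free over $\mathbb Z$.*

1. *Each character $\lambda:\mathbb T\to\overline{\mathbb Q}_\ell$ has an associated irreducible two-dimensional Galois representation $\rho_\lambda$ of $\mathbb F_q(t)$. It is unramified outside $P$ and $\infty$, has determinant $\kappa$, and satisfies $\operatorname{tr}\rho_\lambda(\operatorname{Frob}_Q)=\lambda(T_Q)$.*
2. *Inertia at $P$ acts unipotently in $\rho_\lambda$. On a decomposition group at $\infty$, the representation is an extension of $1$ by $\kappa$.*
3. *The difference of the two cusps of $X_0(P)$ has order $(q^n-1)/(q-1)$ in $J_0(P)$ if $n$ is odd, and order $(q^n-1)/(q^2-1)$ if $n$ is even. It is killed by the Eisenstein ideal.*

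By (3), the quotient of $\mathbb T_P$ by the Eisenstein ideal surjects onto $\mathbb Z_\ell/(q^n-1)$. By (1), this quotient is finite.

### 2.2. Fundamental groups of punctured lines

Let $\operatorname{Conf}_n$ be the scheme over $\mathbb Z[1/\ell]$ of monic squarefree polynomials of degree $n$. Let $\operatorname{PConf}_n$ be the cover obtained by ordering the roots. Put $\Pi=\pi_1(\operatorname{Conf}_n)$, based at a complex point. This group permutes $\{1,\dots,n\}$ and receives a map from $B_n$.

Let $\pi$ be the free pro-$\ell$ group on $\tau_1,\dots,\tau_n$, and put $\tau_\infty=\tau_1\cdots\tau_n$. We regard $\pi$ as the pro-$\ell$ fundamental group of the affine line minus the roots, with the tangential base point at infinity given by $1/t$. The specialization theorem for fundamental groups gives the following standard statement; see [SGA1, XIII] and [Del89, §15].

**Proposition 2.2.1.** *There is a continuous action of $\Pi$ on $\pi$ with these properties.*

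1. *For $\sigma\in\Pi$, the element $\sigma(\tau_i)$ is conjugate to $\tau_{\sigma(i)}^{\kappa(\sigma)}$, and $\sigma(\tau_\infty)=\tau_\infty^{\kappa(\sigma)}$.*
2. *The group $B_n$ acts by the Artin action.*
3. *Let $\varphi=\varphi_P\in\Pi$ be a Frobenius element at $P\in\operatorname{Conf}_n(\mathbb F_q)$. Then $\pi\rtimes\varphi^{\widehat{\mathbb Z}}$ is the quotient of $\pi_1(\mathbb A^1_{\mathbb F_q}-\{P\})$ obtained by replacing its geometric subgroup with the maximal pro-$\ell$ quotient. The $\tau_i$ generate inertia groups above $P$, and $\varphi$ lies in a decomposition group at $\infty$.*

Note that $\kappa(\varphi)=q$, and that $\varphi$ acts on $\{1,\dots,n\}$ as an $n$-cycle.

### 2.3. Averages over primes

**Proposition 2.3.1.** *Let $W$ be a continuous finite-dimensional $\overline{\mathbb Q}_\ell$-representation of $\Pi$ with finite image. Suppose $H^i(\operatorname{PConf}_n(\mathbb C),W)=0$ for all $i<m$, where $m$ is real. Then*
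$$\big|\mathbb E_P\operatorname{tr}(\varphi_P\mid W)\big|\le4^n(\dim W)\,q^{-m/2}.$$

*Proof.* Let $V$ be the standard $(n-1)$-dimensional representation of $S_n$. The function
$$\det(1-\sigma\mid V)=\sum_j(-1)^j\operatorname{tr}(\sigma\mid\wedge^jV)$$
equals $n$ on $n$-cycles and $0$ elsewhere. By the Grothendieck–Lefschetz formula, $n\sum_P\operatorname{tr}(\varphi_P\mid W)$ is therefore an alternating sum of traces of geometric Frobenius on the groups
$$H^i_c\big(\operatorname{Conf}_{n,\overline{\mathbb F}_q},W^\vee\otimes\wedge^jV\big).$$

These groups have the same dimensions as their complex counterparts. Indeed, $\operatorname{PConf}_n$ is the complement of a relative normal crossings divisor in a smooth proper scheme, and the sheaves are tame along this divisor because the base has generic characteristic zero. One applies the comparison theorem there and takes $S_n$-invariants; see [EVW16, Lemma 7.6 and Proposition 7.7].

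By transfer and Poincaré duality, the groups vanish for $i>2n-m$. The space $\operatorname{Conf}_n(\mathbb C)$ decomposes into at most $2^n$ open cells [EL23, §4.3], so their total dimension, over all $i$ and $j$, is at most $2^n2^{n-1}\dim W$. By [Del80], Frobenius eigenvalues on $H^i_c$ have absolute value at most $q^{i/2}$. Finally, there are at least $q^n/(2n)$ primes of degree $n\ge4$. Combining these estimates gives the result. ∎

## 3. A vanishing theorem for pure braid groups

This section is purely topological. We state the result in §3.1 and prove it in §3.2. The proof uses perverse sheaves in the manner of the nonresonance theorems for hyperplane arrangements [CDO03].

### 3.1. The statement

For $S\subset\{1,\dots,n\}$, let $PB_S\subset PB_n$ be the group of pure braids supported in a disc containing exactly the points indexed by $S$. It is well defined up to conjugacy. If $S\subset S'$, then $PB_{S'}$ contains a conjugate of $PB_S$.

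**Theorem 3.1.1.** *Let $W$ be a finite-dimensional representation of $PB_n$ with finite image, over an algebraically closed field of characteristic zero. Let $S_1,\dots,S_k$ be disjoint nonempty subsets of $\{1,\dots,n\}$ such that $W^{PB_{S_j}}=0$ for every $j$. Then*
$$H^i(\operatorname{PConf}_n(\mathbb C),W)=0\qquad\text{for }i<k/2.$$

### 3.2. Restricting to a linear subspace

Let $\iota:\operatorname{PConf}_n(\mathbb C)\to\mathbb P^n$ be the inclusion, with homogeneous coordinates $(z_0:\dots:z_n)$ and hyperplane at infinity $z_0=0$. Put $K=R\iota_*W$.

**Lemma 3.2.1.** *For every linear subspace $Z\subset\mathbb P^n$ of dimension $i$, restriction $H^i(\mathbb P^n,K)\to H^i(Z,K|_Z)$ is injective.*

*Proof.* Choose a flag $Z=Z_i\subset\dots\subset Z_n=\mathbb P^n$. The complex $K[n]$ lies in ${}^pD^{\ge0}$. Restriction to a Cartier divisor, followed by $[-1]$, preserves this condition [BBD82, 4.1.10]. Hence $K|_{Z_d}[d]\in{}^pD^{\ge0}$ for every $d$.

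Since $Z_d-Z_{d-1}$ is affine, Artin vanishing [BBD82, §4.1] gives $H^i_c(Z_d-Z_{d-1},K)=0$ for $i<d$. So every restriction along the flag is injective in degree $i$. ∎

*Proof of Theorem 3.1.1.* Fix $0\le i<k/2$. Let $L\subset\mathbb P^n$ be the linear subspace on which the coordinates indexed by $S_j$ have a common value $w_j$, for each $j$. Then $\dim L\ge k$.

The locus in $L$ where $w_1,\dots,w_k$ take fewer than $k-i$ distinct values is a finite union of linear subspaces of codimension at least $i+1$. Choose an $i$-dimensional linear subspace $Z\subset L$ avoiding it.

For $z\in Z$, partition $\{1,\dots,n\}$ into blocks according to the values of the coordinates of $z$. The stalk $K_z$ is the cohomology of $W$ on the intersection of $\operatorname{PConf}_n(\mathbb C)$ with a small ball about $z$. This intersection is homotopy equivalent to
$$\prod_{\text{blocks }S}\operatorname{PConf}_{|S|}(\mathbb C),$$
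with an additional circle factor if $z_0=0$. The fundamental group of the factor indexed by $S$ maps onto a conjugate of $PB_S$.

As $W$ has finite image, its restriction to this product is a sum of external tensor products of irreducible local systems. At least $k-i$ blocks contain some $S_j$. On each of these blocks, the corresponding factor of every summand has no invariants. By the Künneth formula, $K_z$ has no cohomology below degree $k-i$.

Since $k-i>i$, we get $H^i(Z,K|_Z)=0$. Lemma 3.2.1 completes the proof. ∎

## 4. Identifying the Hecke algebra via fixed points

We introduce the action of $\Pi$ on tuples of vectors in §4.1 and compare its Frobenius fixed points with $\mathbb T_P$ in §4.2. In §4.3 we pass to finite sets. The comparison follows the strategy of [CE05]. Our coordinates are of the kind used for parabolic representations of knot groups, as in [Ril72].

### 4.1. Tuples of transvections

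For a coefficient ring $A$, put $X(A)=(1+\mathfrak m_A)\times\mathfrak m_A\subset A^2$. To $v=(s,y)\in X(A)$ attach the transvection $w\mapsto w+\det(v,w)v$, whose matrix is
$$U_v=\begin{pmatrix}1-sy&s^2\\-y^2&1+sy\end{pmatrix}.$$
Since $\ell$ is odd, $v\mapsto U_v$ is a bijection from $X(A)$ onto the set of matrices in $\operatorname{SL}_2(A)$ that have trace $2$ and reduce to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

These matrices lie in the pro-$\ell$ group of elements of $\operatorname{SL}_2(A)$ with upper unipotent reduction. This group preserves $X(A)$, and $gU_vg^{-1}=U_{gv}$. A tuple $\mathbf v\in X(A)^n$ therefore defines a continuous representation
$$\rho_{\mathbf v}:\pi\to\operatorname{SL}_2(A),\qquad\tau_i\mapsto U_{v_i}.$$

Put $D_\sigma=\operatorname{diag}(\kappa(\sigma),1)$. We define an action of $\Pi$ on $X(A)^n$ by
$$\rho_{\sigma\mathbf v}(g)=D_\sigma\,\rho_{\mathbf v}(\sigma^{-1}g)\,D_\sigma^{-1}.\tag{4.1}$$
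To see that this makes sense, write $\sigma^{-1}\tau_i=g_i\tau_{\sigma^{-1}(i)}^{1/\kappa(\sigma)}g_i^{-1}$ with $g_i\in\pi$. Direct calculation gives $D_\sigma U_{(s,y)}^{1/\kappa(\sigma)}D_\sigma^{-1}=U_{(s,y/\kappa(\sigma))}$, and hence
$$(\sigma\mathbf v)_i=\operatorname{diag}\big(1,\kappa(\sigma)^{-1}\big)\,\rho_{\mathbf v}(g_i)\,v_{\sigma^{-1}(i)}.\tag{4.2}$$

The action is natural in $A$. The standard generators of $B_n$ and their inverses act on adjacent entries by the moves
$$(v,w)\mapsto(U_vw,v),\qquad(v,w)\mapsto(w,U_w^{-1}v).\tag{4.3}$$
A tuple is fixed by $\varphi$ exactly when $\rho_{\mathbf v}$ extends to $\pi\rtimes\varphi^{\widehat{\mathbb Z}}$ with $\varphi\mapsto\operatorname{diag}(q,1)$.

### 4.2. The ring of fixed points

Write $v_i=(s_i,y_i)$. The conditions $\varphi\mathbf v=\mathbf v$ and $s_1=1$ define a quotient $R$ of $\mathbb Z_\ell[[s_i-1,y_i:1\le i\le n]]$. Let $J\subset R$ be the ideal generated by the $s_i-1$ and $y_i$. By (4.2), the tuple $\mathbf v^0$ with all entries $(1,0)$ is fixed, so $R/J=\mathbb Z_\ell$.

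**Lemma 4.2.1.** *The map $\Lambda\to R$ with $x\mapsto y_1$ is surjective. Its kernel contains an element $xG$ with $G(0)=q^n-1$.*

*Proof.* Modulo $J^2$, each $U_{v_i}$ is upper triangular with diagonal $(1-y_i,1+y_i)$. Thus $\rho_{\mathbf v}(g)$ is upper triangular, with diagonal entries of the form $1\pm$ (a linear form in the $y_j$). By (4.2), the following hold modulo $J^2$:
$$y_i\equiv q^{-1}y_{\varphi^{-1}(i)},\qquad s_i\equiv s_{\varphi^{-1}(i)}+(\text{a linear form in the }y_j).\tag{4.4}$$
Since $\varphi$ is an $n$-cycle and $s_1=1$, the module $J/J^2$ is generated by $y_1$ and killed by $q^n-1$. Both assertions follow. ∎

**Proposition 4.2.2.** *There is an isomorphism $\mathbb T_P\simeq\Lambda/(F_P)$ under which $x$ generates the Eisenstein ideal, $F_P$ is distinguished, and $F_P(0)\in(q^n-1)\mathbb Z_\ell^\times$. It can be chosen so that $x\mapsto y_1$ induces an isomorphism $\Lambda/(xF_P)\simeq R$.*

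*Proof.* Let $T\subset\mathbb Z_\ell\times\mathbb T_P$ be the $\mathbb Z_\ell$-subalgebra generated by the pairs $(1+q^{\deg Q},T_Q)$. It is a coefficient ring. We first construct a surjection $R\to T$.

Let $\rho$ be the product of the representation given by $\mathbf v^0$, whose trace is $1+\kappa$, and the $\rho_\lambda$ for the characters $\lambda$ of $\mathbb T_P$. It takes values in $\operatorname{GL}_2(E)$, where $E$ is a finite product of finite extensions of $\mathbb Q_\ell$ containing $T$. By Chebotarev's theorem, its traces lie in $T$ and are congruent to $1+\kappa$ modulo $\mathfrak m_T$.

The geometric fundamental group acts unipotently on the reduction of each component, so its image is pro-$\ell$. Thus $\rho$ factors through $\pi\rtimes\varphi^{\widehat{\mathbb Z}}$. By Theorem 2.1.1(2), we may choose a basis in which $\rho(\varphi)=\operatorname{diag}(q,1)$. Write $\rho=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$.

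Comparing the traces of $g$ and $\varphi g$, and using that $q-1$ is a unit, we find $a(g),d(g)\in1+\mathfrak m_T$ for $g\in\pi$. Consequently
$$b(g)c(h)=a(gh)-a(g)a(h)\in\mathfrak m_T\qquad(g,h\in\pi).$$

Let $\mathcal B\subset E$ be the $T$-module generated by $b(\pi)$. It is finitely generated because $\pi$ is compact. The map $b:\pi\to\mathcal B/\mathfrak m_T\mathcal B$ is a continuous homomorphism, and $b(\varphi g\varphi^{-1})=q\,b(g)$. Since $\varphi\tau_i\varphi^{-1}$ is conjugate in $\pi$ to $\tau_{\varphi(i)}^q$, all the $b(\tau_i)$ agree modulo $\mathfrak m_T\mathcal B$. Nakayama's lemma gives $\mathcal B=T\,b(\tau_1)$.

No component of $\rho$ is lower triangular, so $b(\tau_1)\in E^\times$. Conjugating by a diagonal matrix, we may assume $b(\tau_1)=1$. Then $b(\pi)\subset T$, $c(\pi)\subset\mathfrak m_T$, and $b(\tau_i)\equiv1$ for all $i$.

Each $\rho(\tau_i)$ has trace $2$, so $\rho|_\pi=\rho_{\mathbf v}$ for a $\varphi$-fixed tuple $\mathbf v\in X(T)^n$ with $s_1=1$. The resulting map $R\to T$ is surjective because $T$ is generated by traces. Its composite with $T\to\mathbb Z_\ell$ corresponds to $\mathbf v^0$.

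By Lemma 4.2.1, we now have a surjection $\Lambda\to T$ under which $x$ generates $\ker(T\to\mathbb Z_\ell)$. Its image in $\mathbb T_P$ thus generates the Eisenstein ideal. As $\mathbb T_P$ is finite and free over $\mathbb Z_\ell$, it equals $\Lambda/(F_P)$ for a distinguished polynomial $F_P$. By §2.1, $F_P(0)$ is a nonzero multiple of $q^n-1$. The kernel of $\Lambda\to T$ is therefore $(x)\cap(F_P)=(xF_P)$.

This kernel contains $xG$, so $F_P$ divides $G$. Comparing constant terms shows that $G/F_P$ is a unit. Hence $F_P(0)$ is a unit times $q^n-1$, and $R\to T$ is an isomorphism. ∎

### 4.3. Finite sets of tuples

Let $I\subsetneq\Lambda$ have finite index $\nu$. Define a finite subset of $X(\Lambda/xI)$ by
$$X_I=\big\{(s,xz):s\in1+x\Lambda/xI,\ z\in(\Lambda/I)^\times\big\}.$$
The *color* of $(s,xz)$ is the residue $\xi\in\mathbb F_\ell^\times$ of $z$.

In the coordinates $(s,z)$, the transvection $U_v$ acts by
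$$1+x\begin{pmatrix}-sz&s^2\\-z^2&sz\end{pmatrix}.\tag{4.5}$$
It therefore preserves $X_I$ and preserves colors. By (4.2), $X_I^n$ is stable under $\Pi$, which acts on tuples of colors by
$$(\sigma\xi)_i=\kappa(\sigma)^{-1}\xi_{\sigma^{-1}(i)}.\tag{4.6}$$

**Proposition 4.3.1.** *We have $\#(X_I^n)^{\varphi_P}=(1-1/\ell)\,\nu^2\,p_I(P)$.*

*Proof.* The group $1+x\Lambda/xI$ has order $\nu$. It acts on $X_I^n$ by $h\cdot(s_i,y_i)=(hs_i,h^{-1}y_i)$. This action commutes with $\Pi$, is free, and has exactly one tuple with $s_1=1$ in each orbit.

A fixed tuple in $X_I^n$ with $s_1=1$ gives a map $R\to\Lambda/xI$ with $y_1\mapsto xu$ for some $u\in(\Lambda/I)^\times$. Conversely, any such map reduces to $\mathbf v^0$ modulo $x$, and (4.4) shows that its tuple lies in $X_I^n$.

By Proposition 4.2.2, the map with $y_1\mapsto xu$ exists exactly when $F_P(xu)\in I$. There are $(1-1/\ell)\nu$ units $u$, which gives the formula. These maps are just the surjections $T\to\Lambda/xI$ compatible with the augmentations to $\mathbb Z_\ell$. In particular, $p_I(P)$ does not depend on the chosen generator of the Eisenstein ideal. ∎

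## 5. Computing the monodromy of an obstruction

Throughout this section, $I'\subset I\subsetneq\Lambda$ are ideals of finite index with $[I:I']=\ell$. We assume that $I/I'$ is generated by an element $\eta\in I\cap x\Lambda$. Put $\nu=[\Lambda:I]$ and $\delta=x\eta$. In $\Lambda/xI'$, the element $\delta$ is nonzero and is killed by the maximal ideal.

In §5.1 we express $p_{I'}-p_I/\ell$ as a trace. In §5.2 we verify the hypothesis of Theorem 3.1.1 for the resulting representation.

### 5.1. Comparing consecutive ideals

The fibers of $X_{I'}\to X_I$ are the orbits of translation by $\delta\mathbb F_\ell^2$. Let $Y$ be the quotient of $X_{I'}$ by translation in the first coordinate. This gives maps
$$X_{I'}^n\to Y^n\to X_I^n,$$
each of which is a torsor under $\mathbb F_\ell^n$.

**Lemma 5.1.1.** *The action of $\Pi$ descends to $Y^n$. It is compatible with the first torsor structure when $\Pi$ acts on $\mathbb F_\ell^n$ by permutations. It is compatible with the second when $\Pi$ acts on $\mathbb F_\ell^n$ by (4.6).*

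*Proof.* Replacing $v_i$ by $v_i+\delta(m_i,m_i')$ changes $U_{v_i}$ by
$$\delta\begin{pmatrix}-m_i'&2m_i\\0&m_i'\end{pmatrix}.\tag{5.1}$$
All our matrices have upper unipotent reduction. So $\rho_{\mathbf v}(g)$ changes by $\delta$ times an upper triangular matrix, which is strictly upper triangular if $m'=0$.

Since $v_j$ reduces to $(1,0)$, the vector $\rho_{\mathbf v}(g)v_j$ changes by $\delta(m_j,0)$ if $m'=0$. In general it changes by $\delta(*,m_j')$. Now apply (4.2). ∎

The first torsor carries no obstruction.

**Lemma 5.1.2.** *Every $\varphi$-fixed point of $Y^n$ has exactly $\ell$ fixed lifts to $X_{I'}^n$.*

*Proof.* Choose a lift $\mathbf v$, and write $\varphi\mathbf v=\mathbf v+\delta(m,0)$ with $m\in\mathbb F_\ell^n$. For the permutation action of the $n$-cycle $\varphi$, the operator $\varphi-1$ has a one-dimensional kernel, and its image is the hyperplane of sum zero. It thus suffices to prove $\sum m_i=0$.

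Put $M=\rho_{\mathbf v}(\tau_\infty^{1/q})=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. Computing $\rho_{\varphi\mathbf v}(\tau_\infty)$ by (4.1) and by (5.1) gives
$$\begin{pmatrix}a&qb\\c/q&d\end{pmatrix}=M^q+\delta\begin{pmatrix}0&2\sum m_i\\0&0\end{pmatrix}.$$

By Cayley–Hamilton, $M^q=\alpha M+\beta$ for scalars $\alpha,\beta$, with $\alpha\equiv q$ modulo the maximal ideal. The lower left entries give $(\alpha-1/q)c=0$. As $\ell\nmid q^2-1$, we get $c=0$.

The diagonal entries now give $a^q=a$ and $d^q=d$. Both $a$ and $d$ reduce to $1$, and $\ell\nmid q-1$, so $a=d=1$. The upper right entry of $M^q$ is therefore $qb$, and $\sum m_i=0$. ∎

We analyze the second torsor by Fourier analysis. Fix a primitive $\ell$th root of unity $\zeta\in\overline{\mathbb Q}_\ell$. For $\xi\in(\mathbb F_\ell^\times)^n$ and $\psi\in\mathbb F_\ell^n$, let $W_{\xi,\psi}$ be the space of functions $w:Y^n\to\overline{\mathbb Q}_\ell$ that are supported on tuples of color $\xi$ and satisfy
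$$w(\mathbf v+m)=\zeta^{\psi\cdot m}\,w(\mathbf v)\qquad(m\in\mathbb F_\ell^n).$$
The space of all functions on $Y^n$ is the direct sum of the $W_{\xi,\psi}$. By Lemma 5.1.1, $\Pi$ permutes these summands. It acts on $\xi$ by (4.6), and on $\psi$ by the dual rule $(\sigma\psi)_i=\kappa(\sigma)\psi_{\sigma^{-1}(i)}$.

**Definition 5.1.3.** The pair $(\xi,\psi)$ is *balanced* if $\xi$ takes $e$ distinct values, each $n/e$ times, and $\xi_i\psi_i$ is a nonzero constant independent of $i$. Let $W$ be the sum of the $W_{\xi,\psi}$ over balanced pairs. It is a representation of $\Pi$ with finite image.

**Proposition 5.1.4.** *For every prime $P$ of degree $n$,*
$$p_{I'}(P)-\frac{p_I(P)}\ell=\frac{\operatorname{tr}(\varphi_P\mid W)}{(\ell-1)\nu^2}.$$

*Proof.* Only pairs $(\xi,\psi)$ fixed by $\varphi$ contribute to its trace on the space of functions on $Y^n$. Such a pair satisfies $\xi_{\varphi(i)}=q^{-1}\xi_i$ and $\psi_{\varphi(i)}=q\psi_i$. Since $\varphi$ is an $n$-cycle, either $\psi=0$ or the pair is balanced.

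The summands with $\psi=0$ make up the space of functions on $X_I^n$. Together with Lemma 5.1.2, this gives
$$\frac1\ell\,\#(X_{I'}^n)^\varphi=\#(Y^n)^\varphi=\#(X_I^n)^\varphi+\operatorname{tr}(\varphi\mid W).$$
Now apply Proposition 4.3.1 to $I$ and $I'$. ∎

### 5.2. Local monodromy

We use the coordinates $(s,z)$ on $Y$, so that $s$ is taken modulo $xI$ and $z$ modulo $I'$. For an ideal $\mathfrak a\subset\Lambda$, let $\Gamma(\mathfrak a)\subset\operatorname{SL}_2(\Lambda)$ be the principal congruence subgroup. Since $xI\subset I'$, the finite $\ell$-group
$$H=\Gamma(x\Lambda)/\Gamma(xI)$$
acts on $Y$. Its order is at most $\nu^3$.

By (4.5), each $v\in Y$ defines an element $U_v\in H$, and braids act on $Y^n$ by (4.3). The element
$$\gamma_0=\begin{pmatrix}1&0\\\eta&1\end{pmatrix}\in H$$
acts on $Y$ by $z\mapsto z+\eta$. This is translation by $1\in\mathbb F_\ell$ in the torsor $Y\to X_I$. Here we have used that $\eta\in x\Lambda$.

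**Lemma 5.2.1.** *Let $v_1,\dots,v_4\in Y$ have distinct colors $\xi_1,\dots,\xi_4$, and let $c\in\mathbb F_\ell^\times$. The four elements $(U_{v_i},c/\xi_i)$ generate $H\times\mathbb F_\ell$.*

*Proof.* For $j\ge1$ we have $\Gamma(x^j\Lambda)/\Gamma(x^{j+1}\Lambda)\simeq\mathfrak{sl}_2(\mathbb Z_\ell)$, and commutators induce the Lie bracket. This Lie algebra is perfect because $\ell$ is odd. So the closed commutator subgroup of $\Gamma(x\Lambda)$ is $\Gamma(x^2\Lambda)$, and the Frattini quotient is $\mathfrak{sl}_2(\mathbb F_\ell)$.

Lift the $v_i$ to $\Lambda^2$. By (4.5), in suitable coordinates on $\mathfrak{sl}_2(\mathbb F_\ell)\times\mathbb F_\ell$, the four lifted elements have images $(1,\xi_i,\xi_i^2,c/\xi_i)$. These are linearly independent by the Vandermonde determinant. The lifts therefore topologically generate the pro-$\ell$ group $\Gamma(x\Lambda)\times\mathbb F_\ell$. ∎

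The next proof moves a block of strands with trivial product, a device from the theorem of Conway and Parker; see [FV91, Appendix].

**Proposition 5.2.2.** *Let $(\xi,\psi)$ be balanced. Suppose $S\subset\{1,\dots,n\}$ consists of $\ell\nu^3$ indices of each of four distinct colors. Then $W_{\xi,\psi}^{PB_S}=0$.*

*Proof.* After applying a braid, we may assume that $S=\{1,\dots,4\ell\nu^3\}$ is a succession of $\ell\nu^3$ quadruples, each containing all four colors. Fix $\mathbf v\in Y^n$ of color $\xi$. We will find $\beta\in PB_S$ such that
$$\beta\mathbf v=\mathbf v+m\qquad\text{with }\psi\cdot m=1.$$
Every invariant function in $W_{\xi,\psi}$ must then vanish at $\mathbf v$.

*Step 1: finding a block with trivial product.* Put $g_i=(U_{v_i},\psi_i)\in H\times\mathbb F_\ell$. Let $\Sigma_j$ be the set of ordered products of subsequences of $g_1,\dots,g_{4j}$, including the empty product.

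The set $\Sigma_{j+1}$ contains $\Sigma_j$, as well as $\Sigma_jg_i$ for each $i$ in the next quadruple. Those four elements generate the group, by Lemma 5.2.1. So the sets $\Sigma_j$ grow strictly until they fill $H\times\mathbb F_\ell$, which has order at most $\ell\nu^3$.

There are therefore indices $i_1<\dots<i_h$, all before the last quadruple, with
$$U_{v_{i_1}}\cdots U_{v_{i_h}}=1\text{ in }H,\qquad\psi_{i_1}+\dots+\psi_{i_h}=1.$$
The second move in (4.3) brings these entries to the front without changing them. Call this braid $\alpha$. The first $|S|$ entries of $\alpha\mathbf v$ have the form $(\Theta,w_1,w_2,\dots)$, where $\Theta=(v_{i_1},\dots,v_{i_h})$. The last quadruple is unchanged, so the $U_{w_j}$ generate $H$.

*Step 2: moving the block.* The transvections of $\Theta$ have trivial product, as do those of any translate $g\Theta$ with $g\in H$. Repeating the first move in (4.3) gives
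$$(\Theta,w)\mapsto(w,\Theta)\mapsto(U_w\Theta,w).$$
The first arrow and its inverse move the block past other entries without changing anything. So we can bring the block next to any $w_j$, apply both arrows, and bring it back. The resulting pure braid replaces $\Theta$ by $U_{w_j}\Theta$ and fixes every other entry.

Composing such braids, we obtain $\beta'\in PB_S$ which replaces $\Theta$ by $\gamma_0\Theta$ and fixes every other entry. Put $\beta=\alpha^{-1}\beta'\alpha\in PB_S$. By Lemma 5.1.1, $\beta\mathbf v=\mathbf v+m$, where $m$ is the indicator vector of $\{i_1,\dots,i_h\}$. Thus $\psi\cdot m=1$. ∎

## 6. Determining the distribution

We estimate the effect of one step in §6.1, and deduce the main results in §6.2.

### 6.1. The estimate for one step

**Proposition 6.1.1.** *Let $I'\subset I$ be as in §5. Suppose $\mu\ge[\Lambda:I']$ and $q\ge(2\mu)^{8\mu^3}$. Then*
$$\left|\mathbb E_P\,p_{I'}(P)-\frac1\ell\,\mathbb E_P\,p_I(P)\right|\le\frac12\,q^{\frac14-\frac n{\mu^3}}.$$

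*Proof.* Put $\nu=[\Lambda:I]$, so that $\mu\ge\ell\nu$. In a balanced pair, each of $e\ge4$ colors occurs $n/e$ times. We can therefore choose
$$k=\left\lfloor\frac{n}{e\ell\nu^3}\right\rfloor\ge\frac{5n}{\mu^3}-1$$
disjoint sets $S$ as in Proposition 5.2.2. The inequality uses $e<\ell$ and $\ell\ge5$.

Applying Theorem 3.1.1 to each balanced summand gives $H^i(\operatorname{PConf}_n(\mathbb C),W)=0$ for $i<k/2$. Also $\dim W\le|Y|^n\le\mu^{2n}$. Proposition 2.3.1 now yields
$$\big|\mathbb E_P\operatorname{tr}(\varphi_P\mid W)\big|\le(2\mu)^{2n}q^{-k/4}\le(2\mu)^{2n}\,q^{\frac14-\frac{5n}{4\mu^3}}\le q^{\frac14-\frac n{\mu^3}}.$$
The result follows from Proposition 5.1.4. ∎

### 6.2. Proving the main results

**6.2.1. Proof of Theorem 1.1.3.** Choose a composition series
$$I+x\Lambda=I_0\supset I_1\supset\dots\supset I_h=I.$$
All these ideals are proper, and each has index $\ell$ in the preceding one. Since $I_j=I+(I_j\cap x\Lambda)$, each quotient $I_j/I_{j+1}$ is generated by an element of $x\Lambda$. So Proposition 6.1.1 applies at every step, with $\mu=\nu$.

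Put $\theta=1$ if $q^n-1\in I_0$, and $\theta=0$ otherwise. By Proposition 4.2.2, $p_{I_0}(P)=\theta$ for every $P$. The series $f-f(0)$ is Haar distributed in $x\Lambda$, which surjects onto $I_0/I_j$. Hence $\operatorname{Prob}(f\in I_j)=\theta\ell^{-j}$.

Let $\varepsilon_j=|\mathbb E_P\,p_{I_j}(P)-\theta\ell^{-j}|$ and $\varepsilon=q^{1/4-n/\nu^3}$. Then $\varepsilon_0=0$ and
$$\varepsilon_{j+1}\le\frac{\varepsilon_j}\ell+\frac\varepsilon2.$$
By induction, $\varepsilon_h\le\varepsilon$. ∎

**6.2.2. Proof of Theorem 1.1.2.** Take $I=(\ell,x^r)$, which has index $\ell^r$ and is preserved by every substitution $x\mapsto xu$. Since $F_P\equiv x^{\deg F_P}\pmod\ell$, the number $p_I(P)$ is $1$ if $\operatorname{rank}\mathbb T_P\ge r$ and $0$ otherwise. As $\operatorname{Prob}(f\in I)=\ell^{1-r}$, the claim follows from Theorem 1.1.3. ∎

**6.2.3. Proof of Corollary 1.1.4.** Take
$$I=(\ell^{k_1},\ell^{k_2}x^2,\dots,\ell^{k_r}x^r,x^{r+1}).$$
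This ideal has index $\nu$ and is preserved by every substitution $x\mapsto xu$. Since $\ell^{k_1}\mid q^n-1$, the condition $F_P\in I$ is the divisibility condition in the statement, and $\operatorname{Prob}(f\in I)=\ell^{-(k_1+\dots+k_r)}$. Apply Theorem 1.1.3. ∎
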